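# Prescribed meridians and the nontriviality of the A-polynomial in every 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a null-homologous knot in any closed oriented 3-manifold has trivial A-polynomial only if it bounds a disk. This answers a question of Lin. We prove the analogue for several boundary tori, which answers Malabre's question for links in $S^3$. We also show that a closed oriented 3-manifold has no $S^1\times S^2$ summand exactly when, for every link in it, the meridians can be sent to arbitrarily prescribed conjugacy classes of $SU(2)$.

## 1. Introduction

Three-manifolds are compact, connected and oriented. We identify $SU(2)$ with the unit quaternions. The *angle* of $e^{\theta v}$, for $v$ a unit imaginary quaternion and $\theta\in[0,\pi]$, is $\theta$.

Let $\partial N$ consist of tori $T_1,\dots,T_k$, with $k\ge1$. Call $\xi\in\operatorname{Hom}(H_1(\partial N),\mathbb C^*)\cong(\mathbb C^*)^{2k}$ an *eigenvalue system* of $\rho:\pi_1N\to SL_2(\mathbb C)$ if $\operatorname{tr}\rho(\gamma)=\xi(\gamma)+\xi(\gamma)^{-1}$ for every loop $\gamma$ in $\partial N$.

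The *eigenvalue variety* $\mathcal E(N)$ is the Zariski closure of the set of eigenvalue systems. It has dimension at most $k$ [Ti], [DG, Lemma 2.1]. Reducible representations give a subvariety $\mathcal E^{red}(N)$. A $k$-dimensional component not contained in $\mathcal E^{red}(N)$ is called *nontrivially maximal*.

For the exterior of a null-homologous knot $K$, the curves in $\mathcal E(N)$ are defined by the A-polynomial $A_K(m,l)$ [CCGLS], and $\mathcal E^{red}=\{l=1\}$.

Let $R(N)\subset(S^1)^{2k}$ be the set of eigenvalue systems of $SU(2)$ representations, and $R^*(N)$ the subset coming from irreducible ones. Both are semialgebraic, and $R(N)$ is compact. A semialgebraic subset of $(S^1)^{2k}$ of real dimension $e$ has Zariski closure of complex dimension $e$. In particular $\dim R(N)\le k$.

### Previous results

- Dunfield–Garoufalidis [DG] and Boyer–Zhang [BZ] proved $A_K\ne l-1$ for nontrivial knots in $S^3$. Boden [Bo] and Lin [Lin] proved $\deg_mA_K>0$ for these knots. Lin also showed that for each $|l|=1$ there is $|m|=1$ with $A_K(m,l)=0$.
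- Lin [Lin] proved $A_K\neq l-1$ for a nontrivial null-homologous knot in an irreducible $Y$, provided no representation $\pi_1Y\to SU(2)$ sends $[K]$ to $-1$. This covers null-homotopic knots. He asked whether the proviso can be removed.
- Lidman–Pinzón-Caicedo–Zentner [LPZ], extending Zentner [Ze], found essential curves in the $SU(2)$ pillowcase for knots in homology spheres that have no irreducible $SU(2)$ representation.
- For $k>1$, nontrivially maximal components were known for hyperbolic manifolds (Tillmann [Ti]) and for nontrivial non-Hopf Brunnian links (Malabre [Ma]). Malabre asked which manifolds, and in particular which links in $S^3$, have one. Xie–Zhang [XZ] showed that every nonabelian link group has at least one irreducible $SU(2)$ representation.

### New results

**Theorem A.** *Let $N$ be irreducible, with boundary consisting of $k\geq1$ tori. Assume $N$ is neither $S^1\times D^2$ nor $T^2\times I$.*

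1. *$\dim R^*(N)=k$.*
2. *Suppose that some slope on $\partial N$ is null-homologous in $N$, or that $H_1(N)$ has no element of order $4$, or that $b_1(N)=1$. Then $\dim\big(R(N)\setminus\mathcal E^{red}(N)\big)=k$. Hence $\mathcal E(N)$ has a nontrivially maximal component.*

The two excluded manifolds have abelian fundamental group, so (1) is sharp.

**Corollary B.**

1. *A null-homologous knot $K$ in any closed 3-manifold has $A_K=l-1$ if and only if it bounds an embedded disk.*
2. *The eigenvalue variety of a link in $S^3$ has a nontrivially maximal component if and only if the link is not a split union of unknots and Hopf links.*

**Theorem C.** *For a closed 3-manifold $Y$, the following are equivalent.*

1. *$Y$ contains no non-separating 2-sphere.*
2. *For every link $K_1\cup\dots\cup K_k\subset Y$ and every $(\alpha_1,\dots,\alpha_k)\in[0,\pi]^k$, some $SU(2)$ representation of the link group sends the meridian of each $K_i$ to an element of angle $\alpha_i$.*

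The case of angle $\pi$ is essentially Kronheimer and Mrowka's theorem on $SO(3)$ representations with prescribed $w_2$ [KM2, Theorem 3]. Lin's result for $S^3$ corresponds to the core of a $0$-surgery on a knot in $S^3$.

**Corollary D.**

1. *Let $K\subset Y$ be null-homologous, and suppose its $0$-surgery has no non-separating sphere. Then for each $|l|=1$ there is $|m|=1$ with $A_K(m,l)=0$. In particular $\deg_mA_K>0$.*
2. *Let $N$ have torus boundary, $b_1(N)=1$, and rational longitude $\lambda$. The map $\operatorname{Hom}(\pi_1N,SU(2))\to SU(2)$, $\rho\mapsto\rho(\lambda)$, is onto if and only if no sphere in the filling $N(\lambda)$ meets the core transversely in an odd number of points.*

By Ni [Ni], the hypothesis of D(1) holds for all nontrivial null-homotopic knots in irreducible manifolds. I do not know whether the extra hypotheses in A(2) are needed, or whether $\deg_mA_K>0$ for every nontrivial null-homologous knot.

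Corollary B(1) needs only the short argument of §3. Theorem C comes from comparing two growth rates. If a tuple of angles is omitted, the instanton homology of surgeries with coefficients $-2n_i$ has dimension $o(n_1\cdots n_k)$ (§4). After enlarging the link, that dimension is at least $n_1\cdots n_k$ for suitable arbitrarily large $n_i$ (§5).

## 2. Results used from gauge theory

Floer homology has complex coefficients. Let $w$ be a closed 1-manifold in a closed 3-manifold $M$. An *odd surface* is a closed oriented surface meeting $w$ in an odd number of points. If one exists, instanton homology $I_*(M)_w$ is defined. We use the determinant-one gauge group. A *twisted representation* of $E\subset M$ is a homomorphism $\pi_1(E\setminus w)\to SU(2)$ sending the meridians of $w$ to $-1$.

For a smooth odd $2\pi$-periodic function $g$, define $[g]:SU(2)\to SU(2)$ by $[g](e^{\theta v})=e^{g(\theta)v}$.

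**(F1) Holonomy perturbations** (Floer; see [BD], [KM3, Lemmas 7 and 8], [Do, §5.5], [LPZ, §4]). Take disjoint solid tori $V_j=D^2\times S^1$ in $M\setminus w$, with meridians $a_j$ and longitudes $b_j$, and functions $g_j$ as above. Put $E=M\setminus\bigcup\operatorname{int}V_j$. There is a perturbation $CS+\Phi$ of the Chern–Simons functional whose critical points modulo gauge correspond bijectively to conjugacy classes of twisted representations of $E$ satisfying
$$\rho(a_j)=[g_j](\rho(b_j))\quad\text{for all }j.$$

On $V_j$ the critical point equation is $F_A=\phi_j'(H_A)\,\eta$. Here $H_A$ is the holonomy around the $S^1$ factor, $\eta$ is a 2-form compactly supported in the open disk, and $\phi_j$ is a class function determined by $g_j$. For $g_j=\sin$, the function $\phi_j$ is a nonzero multiple of the trace.

Suppose the $V_j$ miss an odd surface. Then all critical points are irreducible. If they are nondegenerate, possibly after adding a sufficiently small further holonomy perturbation, they generate a complex computing $I_*(M)_w$.

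**(F2) Nonvanishing** [KM4, Theorem 7.21]. If $M$ is irreducible and has an odd surface, then $I_*(M)_w\neq0$.

**(F3) Framed homology** [Sc]. Up to isomorphism, $I^\#(Y,v)$ depends only on $Y$ and $[v]\in H_1(Y;\mathbb Z/2)$. Write $I^\#(Y)$ when $[v]=0$. Then $2\dim I^\#(Y)=\dim I_*(Y\#T^3)_w$, where $w$ is a circle factor of $T^3$. The dimension of $I^\#$ is multiplicative under connected sum and positive for rational homology spheres.

For a framed knot in $Y$ with meridian $\mu$, and $v$ in its complement, there is an exact triangle of 2-handle cobordism maps
$$I^\#(Y,v)\to I^\#(Y_0,v+\mu)\to I^\#(Y_1,v)\to I^\#(Y,v).$$

**(F4) Adjunction** [BS1, Theorem 1.16]. Suppose a cobordism with $b_1=0$ contains a closed connected oriented surface of genus $g\ge1$ and square greater than $2g-2$. Then it induces zero on $I^\#$, for every bundle.

**(F5) Donaldson series.** A surface of genus $g$ is *tight* if its square is $2g-2>0$. Let $X$ be a closed 4-manifold with $b_1=0$ and odd $b^+>1$, containing a tight surface. By [KM1], with $x$ the point class,
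$$D_X^w\big((1+x/2)e^h\big)=e^{h\cdot h/2}f(h),\qquad h\in H_2(X;\mathbb R).$$
Here $f$ is a finite linear combination of exponentials $e^{\kappa\cdot h}$, and each $\kappa$ vanishes on all tight surfaces. Blowing up, with exceptional class $e$ and the same $w$, multiplies $f$ by $\cosh(e\cdot h)$ [FS]. If $X$ is symplectic, then $f\not\equiv0$ for every $w$ [Si, Theorem 1.1].

**(F6) Gluing** [Do, Chapters 6 and 7]. Suppose $X=X_1\cup_MX_2$, and $M$ has an odd surface for $w|_M$. Let $p_i$ be a polynomial in $x$ and $H_2(X_i;\mathbb R)$. Then $D^w_X(p_1p_2)$ is the pairing of relative invariants in $I_*(M)_w$ and its dual, which depend linearly on $p_1$ and $p_2$ respectively.

## 3. Representations near the traceless locus

The next argument combines the closure that Kronheimer and Mrowka use for knot homology [KM4] with the shearing perturbations of Lin [Lin] and Zentner [Ze].

**Proposition 3.1.** *Let $N$ be irreducible with incompressible boundary tori $T_1,\dots,T_k$. Choose a slope $\gamma_i$ on each $T_i$. Let $\mathcal U\subset(S^1)^{2k}$ be an open semialgebraic neighbourhood of $\{\xi:\xi(\gamma_i)^2=-1\text{ for all }i\}$. Then $\dim(R(N)\cap\mathcal U)=k$.*

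*Proof.* Let $F$ be a once-punctured torus, with curves $a,b$ meeting once. Attach a collar $T_i\times[0,3]$ to each $T_i$. Then attach a copy of $F\times S^1$ to each collar, identifying the circle fibre with $\gamma_i$. The resulting closed manifold $M$ is a union of irreducible pieces along incompressible tori, so it is irreducible.

Let $w$ consist of the curve $a\times\{pt\}$ in each copy. The tori $b\times S^1$ are odd. In a twisted representation of $F\times S^1$, the images of $b$ and the fibre anticommute, so the fibre is traceless.

Choose $\delta_i$ dual to $\gamma_i$ on $T_i$. Perturb along $\delta_i\times\{1\}$ with the function $\pm s_i\sin$, and along $(\gamma_i+\delta_i)\times\{2\}$ with $\pm t_i\sin$. Use the framings given by the level tori.

The complement of such a curve $c$ in a thickened torus is a pair of pants times a circle, and $c$ is central in its fundamental group. By (F1), crossing the level of $c$ preserves $\rho(c)$ and multiplies the image of a dual curve by $[g](\rho(c))^{\pm1}$.

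Suppose $\gamma_i,\delta_i$ have eigenvalues $e^{\mathbf ix_i},e^{\mathbf iy_i}$ on $T_i$. With suitable choices of the signs, $\gamma_i\times\{3\}$ then has eigenvalue $e^{\mathbf ix_i''}$, where
$$x_i'=x_i+s_i\sin y_i,\qquad x_i''=x_i'+t_i\sin(x_i'+y_i).$$
Define $G_{s,t}:(S^1)^{2k}\to\mathbb R^k$ by $G_{s,t}=(\cos x_i'')_i$. By (F1) and (F2), the map $G_{s,t}$ has a zero on $R(N)$ for every $(s,t)$. For small $(s,t)$, all zeros of $G_{s,t}$ lie in $\mathcal U$.

We have
$$\frac{\partial x_i''}{\partial s_i}=\big(1+t_i\cos(x_i'+y_i)\big)\sin y_i,\qquad \frac{\partial x_i''}{\partial t_i}=\sin(x_i'+y_i).$$
If both vanish and $|t_i|<1$, then $y_i,x_i'\in\pi\mathbb Z$, so $\cos x_i''=\pm1$. Hence, at every zero with $(s,t)$ small, the derivative of $G$ in the parameters is onto.

If $R(N)\cap\mathcal U$ had dimension less than $k$, it would be a finite union of submanifolds of dimension less than $k$. By parametric transversality, $G_{s,t}$ would have no zero on it for generic small $(s,t)$. This is a contradiction. ∎

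## 4. An omitted tuple of angles forces slow growth

**Lemma 4.1.** *In the setting of (F1), let $A$ be a critical point. Restriction to $E$ injects the kernel of the Hessian at $A$, modulo infinitesimal gauge transformations, into $H^1(E;\operatorname{ad}A)$.*

*Proof.* Let $a$ solve the linearized equation and be $d_A$-exact on $E$. It is then exact on a collar enlargement of $E$ that misses the supports of the forms $\eta$. After subtracting an infinitesimal gauge transformation, we may assume $a$ is supported in the interiors of the solid tori. We work in one of them, $V$, with circle coordinate $s$. Put $H=H_A$.

For any connection $B$, the variation formula for holonomy expresses $d_BH_B$ as an integral that is linear in $\iota_{\partial_s}F_B$. The critical point equation and its linearization give $\iota_{\partial_s}F_{A+\epsilon a}=O(\epsilon^2)$. Therefore $d_AH=0$ and $d_A\dot H+[a,H]=0$, where $\dot H$ is the variation of $H$ in the direction $a$. So the section $\tau=H^{-1}\dot H$ vanishes near $\partial V$ and satisfies
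$$d_A\tau=(1-\operatorname{Ad}H^{-1})\,a.\tag{1}$$

The splitting $\operatorname{ad}A=\mathfrak z\oplus\mathfrak z^\perp$, with $\mathfrak z=\ker(1-\operatorname{Ad}H^{-1})$, is parallel. By (1), the $\mathfrak z^\perp$ part of $a$ equals $d_A\big((1-\operatorname{Ad}H^{-1})^{-1}\tau^\perp\big)$. Subtracting it, we may assume that $a$ takes values in $\mathfrak z$.

For this new $a$, equation (1) says that $\tau$ is parallel, so $\tau=0$. The linearized equation becomes $d_Aa=0$.

The bundle $\mathfrak z$ is flat. Indeed, if $H\neq\pm1$ it is spanned by a parallel section. If $H=\pm1$, then $\phi'(H)=0$ and $A$ itself is flat on $V$. The holonomy of $\mathfrak z$ around $S^1$ is trivial by definition. Since $H^1(V,\partial V;\mathbb R)=0$, we get $a=d_A\zeta$ with $\zeta$ vanishing near $\partial V$. ∎

Let $L\subset Y$ be a framed link with meridians $\mu_i$ and framing curves $\lambda_i$. For a tuple $\mathbf n$ of positive integers, let $Y_{\mathbf n}(L)$ be the surgery with slopes $\lambda_i-2n_i\mu_i$.

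**Proposition 4.2.** *Suppose some tuple in $[0,\pi]^k$ is not the tuple of meridian angles of any $SU(2)$ representation of $\pi_1(Y\setminus L)$. Then there is a constant $C$ such that, for all $\mathbf n$,*
$$\dim I^\#(Y_{\mathbf n}(L))\le C\Big(\prod_i(n_i+1)-\prod_in_i\Big).$$

*Proof.* The realized tuples form a closed set. So they miss some box
$$B=\prod_i[\alpha_i-\delta,\alpha_i+\delta]\subset(0,\pi)^k.$$
Let $M=Y_{\mathbf n}(L)\#T^3$, with $w$ as in (F3). Let $E$ be the complement of the surgery solid tori. It does not depend on $\mathbf n$.

*Step 1: moving the twisting into the box.* As in [KM3], we use a holonomy perturbation to imitate a change of slope. Let $\beta(x)=e^{-1/x}$ for $x>0$ and $\beta(x)=0$ otherwise. Put
$$\sigma(x)=\frac{2\pi\beta(x)}{\beta(x)+\beta(1-x)}.$$
Divide $[\alpha_i-\delta,\alpha_i+\delta]$ into $n_i$ intervals $I_{i,p}=[u_{i,p},u_{i,p}+\epsilon_i]$, for $1\le p\le n_i$. Let $I_{i,0}=[0,\alpha_i-\delta]\cup[\alpha_i+\delta,\pi]$. On $[0,\pi]$ set
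$$h_i(\theta)=\sum_{p=1}^{n_i}\sigma\Big(\frac{\theta-u_{i,p}}{\epsilon_i}\Big),\qquad g_i(\theta)=h_i(\theta)-2n_i\theta.$$
Near $0$ we have $g_i=-2n_i\theta$, and near $\pi$ we have $g_i=2n_i(\pi-\theta)$. So $g_i$ extends to a smooth odd $2\pi$-periodic function.

Let $\Phi$ be the perturbation using $g_i$ on the $i$th surgery torus, with $a_i=\lambda_i-2n_i\mu_i$ and $b_i=\mu_i$. Write $\rho(\mu_i)=e^{\theta_iv_i}$ with $\theta_i\in[0,\pi]$. The condition in (F1) becomes
$$\rho(\lambda_i)=e^{h_i(\theta_i)v_i}.\tag{2}$$

*Step 2: nondegeneracy within a family independent of $\mathbf n$.* The ring of $SL_2$ trace functions of $\pi_1(E\setminus w)$ is generated by the traces of finitely many loops $c_1,\dots,c_r$. At an irreducible representation, the differentials of trace functions separate the elements of $H^1$ with adjoint coefficients [LM]. All twisted representations of $E$ are irreducible, and $H^1(E;\operatorname{ad}\rho)$ injects into $H^1(E\setminus w;\operatorname{ad}\rho)$. So the differentials of the functions $\operatorname{tr}\rho(c_j)$ separate the elements of $H^1(E;\operatorname{ad}\rho)$.

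Represent the $c_j$ by disjoint framed knots in $\operatorname{int}E\setminus w$. Let $\Psi_t$ be the perturbation using $t_j\sin$ along $c_j$. By Lemma 4.1, the differentials of the functions $\partial\Psi_t/\partial t_j$ separate the kernel of the Hessian at every critical point of $CS+\Phi$.

Since the Hessian is self-adjoint, the critical point equation for $CS+\Phi+\Psi_t$, with $t$ as an extra variable, is cut out transversely at $t=0$. By compactness of the critical sets, the same holds for small $t$. By Sard's theorem, there are arbitrarily small $t$ for which all critical points are nondegenerate, hence finite in number. The value of $t$ may depend on $\mathbf n$, but the curves $c_j$ do not.

For small $t$, no critical point has $(\theta_1,\dots,\theta_k)\in B$. Otherwise, letting $t\to0$ would give a twisted representation of $E$ with angles in $B$. Its restriction to $\pi_1(Y\setminus L)$ would contradict the choice of $B$. Fix a small $t\in[-1,1]^r$ with both properties.

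*Step 3: counting.* Let $\Gamma=\pi_1\big(E\setminus(w\cup\bigcup c_j)\big)$. For $\mathbf p$ with $0\le p_i\le n_i$, let $Z_{\mathbf p}\subset\operatorname{Hom}(\Gamma,SU(2))$ be the set of critical representations with $\theta_i\in I_{i,p_i}$ for all $i$. By (2), it is defined by the following conditions:

- the meridian of $w$ maps to $-1$;
- the condition of (F1) for $t_j\sin$ holds along each $c_j$;
- if $p_i=0$, then $\theta_i\in I_{i,0}$ and $\rho(\lambda_i)=1$;
- if $p_i>0$, then $\theta_i\in[u,u+\epsilon]$ and $\rho(\lambda_i)=e^{\sigma((\theta_i-u)/\epsilon)v_i}$, where $(u,\epsilon)=(u_{i,p_i},\epsilon_i)$.

Regard $t$ and the pairs $(u,\epsilon)$ as real parameters. Then every $Z_{\mathbf p}$, for every $\mathbf n$, is a fibre of one of $2^k$ fixed families definable in the o-minimal structure $\mathbb R_{an,\exp}$. The fibres of a definable family have a uniformly bounded number of connected components [DM]. Let $C$ be a common bound.

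Each $Z_{\mathbf p}$ is a finite union of conjugacy classes, which are compact and connected. So it contains at most $C$ classes. It is empty when all $p_i>0$. The number of remaining $\mathbf p$ is $\prod(n_i+1)-\prod n_i$. The result follows from (F1) and (F3). ∎

## 5. Fast growth, and the proof of Theorem C

In the next proof, varying basic classes give independent Floer classes. This is in the spirit of the rank bounds from Stein fillings in [BS2].

**Proposition 5.1.** *Let $P$ be closed and irreducible with $b_1(P)>0$. There is a framed link $J\subset P$ such that every $P_{\mathbf n}(J)$ is a rational homology sphere and*
$$\dim I^\#(P_{\mathbf n}(J))\ge\prod_in_i.$$

*Proof.* *Step 1: a symplectic manifold.* We adapt the construction of [KM2]. The manifold $P$ has a taut foliation [Ga]. Hence $P\times[-1,1]$ has a symplectic form that weakly fills contact structures on both ends. This is [ET], extended to continuous foliations in [Bow] and [KR].

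Attaching Weinstein 2-handles along Legendrian knots preserves the weak filling property [EH]. We attach the following handles.

- On $P\times\{1\}$, attach handles along a Legendrian link $J$ whose components form a basis of $H_1(P;\mathbb Q)$. Give $J$ the framing of these handles.
- On $P\times\{-1\}$, attach handles along a Legendrian link generating $H_1(P;\mathbb Z)$.
- In each of two further disjoint Darboux balls in $P\times\{-1\}$, attach handles along a right-handed trefoil with $tb=1$ and its meridian with $tb=-1$.

Each of the last two pairs gives a Gompf nucleus: a torus $T$ of square $0$ and a sphere $S$ of square $-2$, meeting once. The classes $S+2T$ and $S+3T$ are represented by tight surfaces of genus $2$ and $3$.

The resulting 4-manifold has $H_1=0$. Capping its two boundary components separately embeds it in a closed symplectic manifold $X$ with $H_1(X)=0$ ([El], [KM2, Theorem 8 and Lemma 11]). The two nuclei give $b^+(X)>1$, and $b^+(X)$ is odd because $X$ is symplectic with $b_1=0$.

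Fix one pair $S,T$, and let $w$ be dual to $S$. By (F5), the function $f$ is nonzero and is invariant under translation by the span of $S$ and $T$. The intersection form is nondegenerate on that span. So there is $z_0\in H_2(X;\mathbb R)$ with $z_0\cdot T=0$ and $f(z_0)\ne0$.

Let $U_0$ be the part of $X$ below $P\times\{1\}$. Each component $J_i$ is null-homologous in $U_0$. So the core disk $D_i$ of its handle is completed by a chain in $U_0$ to a class $\Sigma_i$. Adding a multiple of $S$, we arrange $\Sigma_i\cdot T=0$.

*Step 2: blowing up.* Blow up $2n_i$ interior points of each $D_i$. Call the result $\widetilde X$, with exceptional classes $e_{ij}$. Let $U$ be the union of $U_0$ with neighbourhoods of the proper transforms of the $D_i$. Let $U'$ be the closure of its complement. Then $\partial U=P_{\mathbf n}(J)$.

Since $J$ is a rational homology basis, its meridians vanish in $H_1(P\setminus J;\mathbb Q)$ and its framing curves form a basis of that group. Hence $\partial U$ is a rational homology sphere. We obtain an orthogonal splitting
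$$H_2(\widetilde X;\mathbb R)=H_2(U;\mathbb R)\oplus H_2(U';\mathbb R).$$
The first summand is spanned by $H_2(U_0;\mathbb R)$ and the classes $\widetilde\Sigma_i=\Sigma_i-\sum_je_{ij}$. So the second contains every difference $e_{ij}-e_{ij'}$.

Write $z_0=z+z'$ in this splitting. For real $t_i$ and $s_{ij}$, with $\sum_js_{ij}=0$ for each $i$, put
$$h(t)=z+\sum_it_i\widetilde\Sigma_i,\qquad h'(s)=z'+\sum_{i,j}s_{ij}e_{ij}.$$
By the blow-up formula, the Donaldson series of $\widetilde X$ at $h(t)+h'(s)$ is
$$\mathcal D(t,s)=e^{h(t)^2/2}\,e^{h'(s)^2/2}\,f\Big(z_0+\sum_it_i\Sigma_i\Big)\prod_{i,j}\cosh(s_{ij}-t_i).\tag{3}$$

*Step 3: the rank of $\mathcal D$.* By the rank we mean the dimension of the span of the functions $\mathcal D(\cdot,s)$. Equivalently, it is the largest rank of a finite matrix of values of $\mathcal D$.

If $s_1+\dots+s_q=0$, then
$$\prod_{j=1}^q\cosh(s_j-t)=2^{-q}\sum_{p=0}^q\mathsf e_p(e^{2s_1},\dots,e^{2s_q})\,e^{(q-2p)t},$$
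where $\mathsf e_p$ is the elementary symmetric polynomial. On this hyperplane $\mathsf e_q=\mathsf e_0$. The functions $\mathsf e_0,\dots,\mathsf e_{q-1}$ are linearly independent there, because they are sums over disjoint sets of exponentials. So this product has rank $q$.

Ranks multiply over the independent groups of variables indexed by $i$. The remaining factors in (3) are a nonzero analytic function of $t$ and a nowhere vanishing function of $s$. Hence $\mathcal D$ has rank $\prod_i2n_i$.

*Step 4: gluing.* Remove from $U$ a neighbourhood of $T$, together with a neighbourhood of an arc that joins it to $\partial U$ and misses $S$. Add these to $U'$. This splits $\widetilde X$ along $M=P_{\mathbf n}(J)\#T^3$, and $w|_M$ is dual to a circle factor of $T^3$.

Since $h(t)\cdot T=0$, the class $h(t)$ comes from the first side. The class $h'(s)$ comes from the second. Replace $e^{h(t)}$ and $e^{h'(s)}$ by their Taylor polynomials. By (F6), every resulting matrix of Donaldson invariants has rank at most $\dim I_*(M)_w$. This bound passes to the limit. Thus
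$$2\dim I^\#(P_{\mathbf n}(J))=\dim I_*(M)_w\ge\prod_i2n_i.\qquad∎$$

The next lemma is the usual large surgery argument.

**Lemma 5.2.** *Let $K$ be a framed knot in a rational homology sphere $Z$. Let $Z(e)$ be the surgery with slope $\lambda-e\mu$. For all large $n$, the manifold $Z(2n)$ is a rational homology sphere and $\dim I^\#(Z(2n))\ge n\dim I^\#(Z)$.*

*Proof.* Only one slope gives positive $b_1$, which proves the first claim.

Choose a connected oriented surface $F$ of positive genus in the knot exterior, bounded by coherently oriented parallel curves of total class $p\lambda+q\mu$ with $p>0$. Write this class as $p(\lambda-e\mu)+r\mu$, where $r=q+pe$ is positive for large $e$.

In the boundary of the 2-handle of the surgery trace, $\partial F$ is a $(p,r)$ torus link, up to mirror image. Cap it off with its fibre surface. This gives a closed connected surface of square $-pr$ and genus $g\geq1$, where
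$$2g-2=pr-p-r-\chi(F).$$
For large $e$ we have $2g-2<pr$.

The cobordism $Z(e)\to Z$ in the exact triangle is this trace with its orientation reversed. It has $b_1=0$, so it induces zero by (F4). For $v\in\{0,\mu\}$ and large $e$, (F3) therefore gives
$$\dim I^\#(Z(e+1),v+\mu)=\dim I^\#(Z(e),v)+\dim I^\#(Z).$$
Applying this twice shows that $\dim I^\#(Z(2n))-2n\dim I^\#(Z)$ is eventually constant. Since $\dim I^\#(Z)>0$, the lemma follows. ∎

**Proof of Theorem C.** If $Y$ has a non-separating sphere, a knot meeting it once has null-homotopic meridian. So (2) implies (1).

Assume (1). Then $Y=P_1\#\cdots\#P_r\#Z$, where each $P_j$ is irreducible with $b_1>0$, and $Z$ is a rational homology sphere. Let $J$ be the union of the links given by Proposition 5.1.

Suppose a link $L$ omits a tuple of angles. Frame $L$ arbitrarily and isotope it off $J$. Then $L\cup J$ also omits a tuple, obtained by assigning angle $0$ to the components of $J$. Let $k$ be the number of components of $L\cup J$, and $C$ its constant from Proposition 4.2.

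Given $n$, take $n_i=n$ on all components of $J$. By Proposition 5.1 and (F3), this surgery on $J$ is a rational homology sphere with $\dim I^\#\ge n^{|J|}$. Now apply Lemma 5.2 to the components of $L$ one at a time, choosing each $n_i\ge n$ sufficiently large. We obtain $\mathbf n$ with all $n_i\geq n$ and
$$\dim I^\#(Y_{\mathbf n}(L\cup J))\ge\prod_in_i.$$
Proposition 4.2 then gives $1\le C\big((1+1/n)^k-1\big)$. This is false for large $n$. ∎

## 6. The remaining proofs

We use the classical construction of binary dihedral representations from twisted cocycles.

**Lemma 6.1.** *Let $\partial N$ consist of $k$ tori. If a slope $\lambda$ has finite even order $d$ in $H_1(N)$, then $\dim R^*(N)=k$.*

*Proof.* Choose a class in $H_2(N,\partial N)$ with boundary $d\lambda$, and let $\varphi:\pi_1N\to\mathbb Z$ be its Poincaré dual. Then $\varphi$ is even on $\partial N$, and $\varphi(\lambda)=0$. The class $\varphi$ is not divisible by $2$, since $(d/2)\lambda\neq0$ in $H_1(N)$. So $\chi=(-1)^\varphi$ is a nontrivial character that is trivial on the boundary.

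Each cocycle $u\in Z^1(\pi_1N;\mathbb R_\chi)$ defines a representation
$$\rho_u(g)=e^{\mathbf iu(g)}\,\mathbf j^{\varphi(g)}.$$
On boundary loops it equals $\pm e^{\mathbf iu(g)}$. By Poincaré–Lefschetz duality, the image of $H^1(N;\mathbb R_\chi)$ in $H^1(\partial N;\mathbb R)$ is half-dimensional, so it has dimension $k$.

For generic $u$, some boundary loop has noncentral image. That image does not commute with $\rho_u(g)$ when $\varphi(g)$ is odd. Such $\rho_u$ are irreducible, and their eigenvalue systems form a set of dimension $k$. ∎

**Proof of Corollary D.** (1) Let $N$ be the exterior of $K$, and apply Theorem C to the core of the $0$-surgery. For each $|l|=1$ we get a point $(m,l)\in R(N)$. All but finitely many points of $\mathcal E(N)$ are zeros of $A_K$. So the set of $l\in S^1$ over which $A_K$ has a zero with $|m|=1$ is cofinite. It is also closed, so it is all of $S^1$. This is impossible for a nonzero polynomial in $l$ alone.

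(2) A sphere meeting the core an odd number of times expresses $1$ as a product of an odd number of conjugates of $\lambda^{\pm1}$. This rules out $\rho(\lambda)=-1$.

Conversely, suppose there is no such sphere. If $N(\lambda)$ has no non-separating sphere, apply Theorem C. Otherwise $N(\lambda)=(S^1\times S^2)\#Z$ with $b_1(Z)=0$, and a sphere generates $H_2(N(\lambda))$.

Let $d$ be the order of $\lambda$ in $H_1(N)$. Capping off a surface with boundary $d\lambda$ gives a class meeting the core algebraically $d$ times. That class is a multiple of the sphere, so $d$ is even.

Take $\varphi$ and $\chi$ as in Lemma 6.1. They descend to $\pi_1N(\lambda)=\mathbb Z*\pi_1Z$, where $\chi$ is trivial on $\pi_1Z$ and nontrivial on $\mathbb Z$. Since $b_1(Z)=0$, it follows that $H^1(N(\lambda);\mathbb R_\chi)=0$.

A cocycle $u$ with $u(\lambda)=0$ descends to $N(\lambda)$. It is therefore a coboundary and vanishes on $\partial N$. The proof of Lemma 6.1 gives a cocycle that is nonzero on $\partial N$, so this cocycle has $u(\lambda)\neq0$. Then $\rho_{tu}(\lambda)=e^{\mathbf itu(\lambda)}$ meets every conjugacy class as $t$ varies. ∎

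**Proof of Theorem A.** The boundary of $N$ is incompressible, because $N$ is irreducible and is not a solid torus. Note that $R(N)\setminus\mathcal E^{red}(N)\subset R^*(N)$.

*Case 1: some slope $\gamma$ has finite order $d$ in $H_1(N)$, with $4\nmid d$.* On $\mathcal E^{red}$ we have $\xi(\gamma)^d=1$, so $\xi(\gamma)^2\ne-1$. Apply Proposition 3.1 with $\gamma$ among the chosen slopes and $\mathcal U=(S^1)^{2k}\setminus\mathcal E^{red}$. This gives $\dim(R(N)\setminus\mathcal E^{red})=k$.

*Case 2: no slope has finite order.* We first find an irreducible filling.

By geometrization, each JSJ piece meeting $\partial N$ is hyperbolic, or is Seifert fibred over an orbifold of negative Euler characteristic. The only other possibilities are that $N$ is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. The first is excluded, and the second has a slope of finite order.

On each $T_i$ in a hyperbolic piece, exclude the finitely many slopes required by Thurston's hyperbolic Dehn filling theorem. On each $T_i$ in a Seifert piece, exclude the slopes meeting the fibre at most $D$ times. Choose $D$ so large that the filled base orbifolds still have negative Euler characteristic. For any allowed slopes $\gamma_1,\dots,\gamma_k$, all filled pieces are irreducible with incompressible or empty boundary. Hence $N(\gamma_1,\dots,\gamma_k)$ is irreducible.

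The excluded slopes on $T_i$ have at most one accumulation point in $\mathbb PH_1(T_i;\mathbb R)$, so they are nowhere dense.

The kernel $\Lambda$ of $H_1(\partial N;\mathbb R)\to H_1(N;\mathbb R)$ is a rational Lagrangian subspace. By assumption it meets each $H_1(T_i;\mathbb R)$ trivially. Taking symplectic complements shows that it projects onto each $H_1(T_i;\mathbb R)$. So some rational vector of $\Lambda$ has all its components nonzero and of allowed slope. Clearing denominators and torsion gives a relation
$$\sum_ic_i\gamma_i=0\quad\text{in }H_1(N;\mathbb Z),\qquad c_i\neq0,$$
with $N(\gamma_1,\dots,\gamma_k)$ irreducible.

Apply Theorem C to the cores of this filling. The angles $\theta_i$ of the $\gamma_i$ take every value in $[0,\pi]^k$ on $R(N)$. On $R(N)\cap\mathcal E^{red}$ they lie in the finitely many hyperplanes $\sum\pm c_i\theta_i\in2\pi\mathbb Z$. Hence $\dim(R(N)\setminus\mathcal E^{red})=k$.

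*Case 3: some slope $\lambda$ has finite order $d$ divisible by $4$.* Lemma 6.1 gives $\dim R^*(N)=k$. This completes the proof of (1).

Under either of the first two hypotheses of (2), Case 1 or Case 2 applies. It remains to treat Case 3 when $b_1(N)=1$, which forces $k=1$. Every closed oriented surface in $N(\lambda)$ meets the core algebraically a multiple of $d$ times, hence an even number of times. By Corollary D(2), $\lambda$ takes every angle on $R(N)$. Since $\xi(\lambda)^d=1$ on $\mathcal E^{red}$, this proves (2). ∎

**Proof of Corollary B.** (1) If $K$ bounds a disk, its longitude is null-homotopic in the exterior, so $A_K=l-1$.

Otherwise, write the exterior as $N'\#Z$, with $N'$ irreducible and $Z$ closed. The longitude is null-homologous in $N'$. If $N'$ were a solid torus, the longitude would bound its meridian disk, and $K$ would bound a disk. So Theorem A(2) applies to $N'$. Representations of $\pi_1N'$ extend trivially over $\pi_1Z$. Hence $A_K$ has a factor other than $l-1$.

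(2) The exterior of a link is the connected sum of the irreducible exteriors of its nonsplit pieces. Both $\mathcal E$ and $\mathcal E^{red}$ are the products of the corresponding varieties of the pieces. If every piece is an unknot or a Hopf link, then $\mathcal E=\mathcal E^{red}$.

Any other piece has torsion-free $H_1$, and its exterior is neither $S^1\times D^2$ nor $T^2\times I$. By Theorem A(2) it has a nontrivially maximal component. The product of that component with top-dimensional reducible components of the other pieces is nontrivially maximal. ∎
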